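# An effective virtual fibering theorem, with congruence fibrations for all Bianchi groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agol proved that some cover in a RFRS tower of an irreducible 3-manifold with $\chi=0$ fibers over the circle. We give an explicit stopping time. If the base has $t$ tetrahedra, a cover in the tower fibers as soon as its combinatorial systole exceeds $2t$. We also show that the congruence subgroups of levels $4,8,16,\dots$ in a right-angled Coxeter group form a RFRS tower. Together these results give singly exponential bounds on the degree of a fibered cover. They also show that every Bianchi orbifold fibers on a principal congruence cover, of level bounded in terms of the discriminant.

## 1. Introduction

Put $\operatorname{rad}G=\ker(G\to H_1(G;\mathbb Q))$. As in [WY], a *partial RFRS tower* is a chain $G=G_0\ge\dots\ge G_k$ of finite-index subgroups with $G_{i+1}\ge\operatorname{rad}G_i$. Its preimage under any homomorphism is again a partial RFRS tower. A *RFRS tower* is an infinite such chain of normal subgroups with trivial intersection. We use the same words for the corresponding covers.

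A class in $H^1(M;\mathbb R)$ is *quasi-fibered* if it is a limit of positive multiples of classes of fibrations $M\to S^1$. Equivalently, it lies in the closed cone over a fibered face of the Thurston norm ball.

### Previous results

Let $M$ be a compact, connected, orientable, irreducible 3-manifold with $\chi(M)=0$. Agol [A1, Theorem 5.1] proved that if $M$ has a RFRS tower, then each non-zero class becomes quasi-fibered in some cover in the tower. Friedl and Kitayama [FK] gave another proof. Kielak [K1] and Fisher [F] extended the criterion to algebraic fibering of RFRS groups; see the survey [K2]. By Agol [A2] and Wise [W], the theorem applies to a finite cover of every finite-volume hyperbolic 3-manifold.

These results do not say how far up the tower one must go. Agol [A1, §9] raised the problem of computing the index of a fibered cover for Bianchi groups and for ideal right-angled reflection groups. Agol and Stover [AS] record that finding fibered covers effectively is open. The closest results I know are these.

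- Jankiewicz, Norin and Wise [JNW] construct explicit fibered covers for certain right-angled reflection groups.
- Chu [C] and DeBlois, Miller and Patel [DMP] bound the index of a *special* subgroup in Bianchi groups and related lattices.
- Agol and Stover [AS] prove that the Bianchi group of $\mathbb Q(\sqrt{-d})$ fibers on a congruence subgroup if $d\not\equiv-1\pmod 8$, and for some individual further values of $d$. They give no bound on the level.

### New results

Triangulations are simplicial. The *dual graph* $\mathcal D(M)\subset M$ has a vertex in each tetrahedron and an edge through each interior triangle. A *closed trail* is a loop in $\mathcal D(M)$ that uses no edge twice. A loop is *essential* if it is not null-homotopic in the manifold.

**Theorem A.** *Let $M$ be a triangulated compact, connected, orientable, irreducible 3-manifold with $\chi(M)=0$ and $\pi_1M\neq1$. Let $M_k\to\dots\to M_0=M$ be a partial RFRS tower. Suppose that*

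$(*)$ *no essential closed trail of $M$ lifts to a loop in $M_k$ that is zero in $H_1(M_k;\mathbb Q)$.*

*Then $M_k$ fibers over the circle, and every non-zero class of $H^1(M;\mathbb R)$ pulls back to a quasi-fibered class of $M_k$.*

If $M$ has $t$ tetrahedra, then $\mathcal D(M)$ has at most $2t$ edges. So $(*)$ holds whenever every essential loop in $\mathcal D(M_k)$ has more than $2t$ edges. This eventually happens in any RFRS tower, so Theorem A contains Agol's theorem. It replaces his residual hypothesis by a condition on an explicit finite list of loops, and it identifies the cover.

There is also a geometric form (Corollary 7.2). Over a closed hyperbolic manifold $M$ of systole greater than $\varepsilon$, the cover $M_k$ fibers once its systole exceeds $C(\varepsilon)\operatorname{vol}(M)$.

For degree bounds, let $\iota\colon\pi_1M\to H$ be a homomorphism to a group with a given generating set. Label the oriented edges of $\mathcal D(M)$ by elements of $H$, with opposite orientations receiving inverse labels, so that the product along each based loop is its image under $\iota$. We say $\iota$ has *length at most $\Lambda$* if this can be done with the word lengths of the labels, summed over unoriented edges, totalling at most $\Lambda$. For instance, labels of length at most $\lambda$ give $\Lambda=2\lambda t$.

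**Theorem B.** *Let $M$ be as in Theorem A, and let $\iota\colon\pi_1M\to H$ be injective of length at most $\Lambda$. The conclusion of Theorem A holds for a regular cover whose degree is a power of $2$ and is at most*

1. *$3^{8n^2\Lambda}$, if $H$ is a right-angled Artin group on $n$ generators;*
2. *$3^{2^rn^2\Lambda}$, if $H$ is a right-angled Coxeter group on $n$ generators whose commutation graph is $r$-colourable.*

*Moreover, the reflection orbifold of any finite-volume right-angled polyhedron in $\mathbb H^3$ with $n$ faces has a fibered manifold cover of degree at most $3^{128n^3}$.*

For an imaginary quadratic field $K$ with discriminant $d_K$ and ring of integers $\mathcal O$, let $\Gamma_K(m)$ be the principal congruence subgroup of level $m$ in $\mathrm{SL}_2(\mathcal O)$.

**Theorem C.** *There is an absolute constant $C$ with the following property. For every imaginary quadratic field $K$, the group $\Gamma_K(4)$ has a RFRS tower of congruence subgroups, and*
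$$\mathbb H^3/\Gamma_K(2^k)\ \text{ fibers over the circle for all }k\ge C|d_K|^{3/2}.$$
*In particular, the Bianchi orbifold has a fibered congruence cover of degree $\exp(O(|d_K|^{3/2}))$.*

*Also, for every rational quadratic form $q$ of signature $(3,1)$, some congruence subgroup of $\mathrm{SO}^+(q;\mathbb Z)$ is the group of a fibered manifold.*

Thus Theorem C removes the restriction on $d$ in [AS] and bounds the level.

I do not claim that these bounds are optimal. Nor do I obtain a bound for arbitrary hyperbolic 3-manifolds, since by this method that would also require an effective construction of special covers.

### Method

The strategy of perturbing a class in each cover and lifting its guts is Agol's. The new point is to replace the guts by a graph whose components, at every level of the tower, map injectively on edges to the dual graph of the *base* manifold. We prove that if this graph contains no essential loop, then the class is fibered. No induction on complexity is needed.

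The construction in §5 refines the wall-counting argument of [A1, Theorem 2.2]. The idea of embedding Bianchi groups in right-angled reflection groups comes from [ALR] and [C].

## 2. Taut surfaces and the guts graph

In §§2–3, $N$ is a triangulated compact, connected, oriented, irreducible 3-manifold with infinite fundamental group. Its boundary is a possibly empty union of incompressible tori. Such an $N$ is aspherical, and its finite covers have the same properties.

Surfaces are properly embedded, and $[F]\in H^1(N;\mathbb Z)$ is the class dual to an oriented surface $F$.

### Least-weight taut surfaces

A non-empty oriented surface is *taut* if it is incompressible, realizes the Thurston norm of its class, and has no null-homologous non-empty union of components. A taut surface has no sphere, disc or boundary-parallel components. It is therefore boundary-incompressible, and its boundary curves are essential.

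A taut surface is *lw-taut* if it meets the 1-skeleton in the fewest points among taut surfaces in its class.

For a normal surface $F$, let $\mathcal C(F)$ be the cone of non-negative real solutions of the matching equations that use only disc types occurring in $F$. This is a rational polyhedral cone. Its non-zero integer points are normal surfaces, which are said to be *carried* by it.

We use the following results of Tollefson and Wang, on which Agol's proof also rests; see [A1, §§4–5].

- **(T1)** [TW] Every non-zero integral class is represented by an lw-taut normal surface.
- **(T2)** [TW, Theorem 3.3] Let $F$ be an lw-taut normal surface. The surfaces carried by $\mathcal C(F)$ can be oriented, with $F$ keeping its orientation, so that all of them are lw-taut and normal sums satisfy $[G+G']=[G]+[G']$. Hence $G\mapsto[G]$ extends to a linear map $h_F\colon\mathcal C(F)\to H^1(N;\mathbb R)$.
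- **(T3)** [TW, Theorem 3.7] Every non-zero integral class has a positive multiple represented by a *complete* lw-taut normal surface $E$. This means that whenever $\mathcal C(E)$ carries $G$, it carries every lw-taut normal surface in the class $h_E(G)$.
- **(T4)** [T, Theorem 3.2] The preimage of an lw-taut normal surface in a finite regular cover is lw-taut for the lifted triangulation.

### The guts graph

A normal surface $F$ cuts edges into *segments*, triangles into *patches*, and tetrahedra into *blocks*. We take all of these to be closed.

In each triangle exactly one patch meets all three sides, and we call it *central*. Every other patch lies between two parallel normal arcs, or between a vertex and an arc cutting off that vertex.

A block is *non-central* if it lies between two parallel normal discs, or between a vertex and a normal triangle cutting off that vertex. The remaining blocks are *central*. There are two cases.

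- A tetrahedron without quadrilaterals has one central block, which contains all four central patches.
- A tetrahedron $abcd$ with quadrilaterals separating $ab$ from $cd$ has two central blocks. One contains the central patches of $abc$ and $abd$. The other contains those of $acd$ and $bcd$.

The *guts graph* $\mathcal G_F\subset N\setminus F$ has a vertex in each central block, and an edge through the central patch of each interior triangle.

As an abstract graph, $\mathcal G_F$ is obtained from $\mathcal D(N)$ by splitting in two each vertex whose tetrahedron contains a quadrilateral. The splitting depends only on the quadrilateral type. The natural map $\mathcal G_F\to\mathcal D(N)\subset N$ is homotopic to the inclusion, by a straight-line homotopy in each tetrahedron. Two properties follow directly.

- **(G1)** The map $\mathcal G_F\to\mathcal D(N)$ is bijective on edges. If every disc type of $F$ occurs in $F'$, there is a factorization $\mathcal G_{F'}\to\mathcal G_F\to\mathcal D(N)$.
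- **(G2)** For a covering map $p$, we have $\mathcal G_{p^{-1}F}=p^{-1}\mathcal G_F$.

**Lemma 2.1.** *Let $F$ be an lw-taut normal surface, and let $\mathcal U$ be a neighbourhood of $[F]$ in $H^1(N;\mathbb R)$. There is an lw-taut normal surface $F'$ such that:*

1. *every disc type of $F$ occurs in $F'$;*
2. *a positive multiple of $[F']$ lies in $\mathcal U$;*
3. *every loop in $\mathcal G_{F'}$ is zero in $H_1(N;\mathbb Q)$.*

*Proof.* As $E$ ranges over complete surfaces, only finitely many pairs $(\mathcal C(E),h_E)$ occur. Indeed, there are finitely many sets of disc types, each cone is spanned by finitely many surfaces, and each surface has finitely many orientations.

By (T3), the finitely many rational polyhedral cones $h_E(\mathcal C(E))$ contain all rational classes. Being closed, they cover $H^1(N;\mathbb R)$. The union of those with non-empty interior is then closed and dense, so these already cover.

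Choose a complete $E$ such that $h_E(\mathcal C(E))$ has non-empty interior and contains $[F]$. By rationality, $m[F]=h_E(G)$ for some integer $m>0$ and some surface $G$ carried by $\mathcal C(E)$. The surface $mF$ is lw-taut by (T2), so $\mathcal C(E)$ carries it by completeness.

Put $F'=jG+E$. It is lw-taut with class $jm[F]+[E]$, and it has the same disc types as $E$. So (1) holds, and (2) holds for large $j$.

Let $\gamma$ be a loop in $\mathcal G_{F'}$, and let $G'$ be any surface carried by $\mathcal C(E)$. By (G1), $\gamma$ is homotopic into $\mathcal G_{G'}$, which misses $G'$. Hence $h_E(G')$ vanishes on $\gamma$. These classes span $H^1(N;\mathbb R)$, which proves (3). ∎

## 3. Inessential guts force a fibration

**Proposition 3.1.** *Let $F$ be a taut normal surface in $N$. If every loop in $\mathcal G_F$ is null-homotopic in $N$, then $[F]$ is the class of a fibration.*

*Proof.* Let $\widetilde F$ be the preimage of $F$ in the contractible universal cover $\widetilde N$. Each component of $\widetilde F$ is separating, non-compact and contractible.

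Let $X$ be the closure of a component of $\widetilde N\setminus\widetilde F$, and put $R=X\cap\widetilde F$. The main task is to show that $R$ has at most two components.

All chains have coefficients in $\mathbb Z/2$. The blocks are the 3-cells of a cell structure on the connected non-compact 3-manifold $X$. We write $\partial$ for the cellular boundary relative to $\partial X$. Since $X$ is connected:

$(\dagger)$ A finite or infinite sum of blocks with zero relative boundary is either $0$ or the sum of all blocks of $X$. In particular, a finite one is $0$.

**Step 1: labels and clusters.** The *label* of a subset of $X$ is the set of components of $R$ that it meets. From the description in §2:

- a non-central block or patch has a label with one or two elements;
- every patch of a non-central block is non-central and has the same label as the block;
- the two segments of a non-central patch have the same label as the patch.

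Below, $e$ ranges over sets of one or two components of $R$.

By hypothesis, each component of the preimage of $\mathcal G_F$ in $\widetilde N$ is finite. For each such component in $X$, call the sum $Q$ of its central blocks a *cluster*. Every central block of $X$ belongs to exactly one cluster.

The two blocks adjacent to an interior central patch belong to the same cluster, so $\partial Q$ consists of non-central patches. Sort them by label:
$$\partial Q=\sum_e V_{Q,e}.$$
The chain $\partial V_{Q,e}$ consists of segments labelled $e$. Since $\partial\partial Q=0$, each $V_{Q,e}$ is a relative cycle.

**Step 2: each $V_{Q,e}$ is zero in $H_2(X,\partial X)$.** The Mayer–Vietoris sequence for $\widetilde N$ cut along $\widetilde F$ gives $H_2(X)=0$. Also $H_1(R)=0$, and $X\cap\partial\widetilde N$ is a disjoint union of planes and of strips $S\cong\mathbb R\times[0,1]$. We therefore have injections
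$$H_2(X,\partial X)\hookrightarrow H_1(\partial X)\hookrightarrow H_1(\partial X,R)=\bigoplus_S H_1(S,\partial S).$$

The $S$-coordinate of $[V_{Q,e}]$ is represented by segments in $S$, all labelled $e$. If this coordinate is non-zero, these segments together meet both lines of $\partial S$. In that case the label of $S$ is exactly $e$.

So for each strip $S$, at most one $e$ gives a non-zero $S$-coordinate. But $\sum_e[V_{Q,e}]=[\partial Q]=0$. Hence all coordinates vanish, as claimed.

Thus there is a finite sum of blocks $U_{Q,e}$ with $\partial U_{Q,e}=V_{Q,e}$. By $(\dagger)$ it is unique, and $\sum_eU_{Q,e}=Q$.

**Step 3: $R$ has at most two components.** The stabilizer of $X$ in $\pi_1N$ acts freely on the blocks of $X$, with finitely many orbits. So there are finitely many orbits of pairs $(Q,e)$ with $V_{Q,e}\neq0$. The chains $U_{Q,e}$ are equivariant, by uniqueness. It follows that each block occurs in only finitely many of them.

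Let $B_e$ be the sum of all non-central blocks labelled $e$. We can now define the possibly infinite chain
$$Z_e=B_e+\sum_QU_{Q,e}.$$

Only non-central patches labelled $e$ can occur in $\partial B_e$ or in $\sum_QV_{Q,e}$. For an interior such patch, the first coefficient counts the adjacent non-central blocks, and the second counts the adjacent central blocks. The total is two. Therefore $\partial Z_e=0$.

On the other hand, $\sum_eZ_e$ is the sum of all blocks of $X$. So some $Z_e$ is non-zero, and by $(\dagger)$ it contains every block. Fix this $e$.

Suppose that $A$ is a component of $R$ not belonging to $e$. Consider the infinitely many blocks of $X$ that have a normal disc in $A$. None of them occurs in $B_e$.

If two discs of $A$ share an arc, their blocks share a patch that meets $A$. This patch does not occur in any $V_{Q,e}$, so each $U_{Q,e}$ contains both blocks or neither. Since $A$ is connected and $U_{Q,e}$ is finite, $U_{Q,e}$ contains none of these blocks.

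Hence none of them occurs in $Z_e$, a contradiction. So every component of $R$ belongs to $e$, and there are at most two.

**Step 4: conclusion.** Orient the edges of the tree dual to $\widetilde F$ by the transverse orientation of $F$. Each vertex has both an incoming and an outgoing edge. Otherwise the components of $F$ adjacent to some component of $N\setminus F$ would form a null-homologous union.

By Step 3, the tree is therefore a coherently oriented line. An element $g\in\pi_1N$ translates it by $[F](g)$. So $\ker[F]$ is an edge stabilizer, that is, the fundamental group of a component of $F$.

In particular, $\ker[F]$ is finitely generated and torsion-free. Stallings's fibration theorem [S] shows that $[F]$ is the class of a fibration. ∎

## 4. Proof of Theorem A

The dual graph carries $\pi_1M\ne1$, so some embedded cycle in it is essential. If $b_1(M)=0$, then $M_k=M$ and this cycle violates $(*)$. Hence $b_1(M)>0$, and it suffices to prove the assertion about classes.

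Since $M$ is irreducible and $\chi(M)=0$, its boundary consists of tori. If one of them is compressible, then $M$ is a solid torus and the result is clear. Otherwise §§2–3 apply to every $M_i$.

The quasi-fibered classes form a closed set invariant under positive scaling. So we need only treat a non-zero integral class $\phi$.

Represent $\phi$ by an lw-taut normal surface, using (T1), and apply Lemma 2.1 to obtain $F_0\subset M_0$. Suppose $F_i\subset M_i$ has been constructed. The covering $p\colon M_{i+1}\to M_i$ is regular, so $p^{-1}F_i$ is lw-taut by (T4). Apply Lemma 2.1 to it to obtain $F_{i+1}$.

By choosing the neighbourhoods small enough at each step, we can make a positive multiple of $[F_k]$ as close as we wish to the pullback of $\phi$. It remains to show that $[F_k]$ is the class of a fibration.

**Claim.** *Each component of $\mathcal G_{F_i}$ maps to $\mathcal D(M)$ injectively on edges.*

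For $i=0$ this is (G1). Assume it for $i$. By Lemma 2.1(3), every loop in $\mathcal G_{F_i}$ represents an element of the normal subgroup $\operatorname{rad}\pi_1M_i$, which is contained in $\pi_1M_{i+1}$. So by (G2), each component of $\mathcal G_{p^{-1}F_i}$ maps isomorphically to a component of $\mathcal G_{F_i}$. By Lemma 2.1(1) and (G1), the map $\mathcal G_{F_{i+1}}\to\mathcal G_{p^{-1}F_i}$ is bijective on edges. Composing these maps proves the claim for $i+1$.

Now let $\gamma$ be an embedded cycle in $\mathcal G_{F_k}$. By the claim, its image in $\mathcal D(M_k)$ is a lift of a closed trail of $M$. By Lemma 2.1(3), it is zero in $H_1(M_k;\mathbb Q)$. Hypothesis $(*)$ therefore implies that $\gamma$ is null-homotopic in $M_k$.

The fundamental group of a connected graph is generated by conjugates of embedded cycles. So every loop in $\mathcal G_{F_k}$ is null-homotopic in $M_k$, and Proposition 3.1 completes the proof. ∎

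## 5. Congruence towers of right-angled Coxeter groups

Let $W$ be a right-angled Coxeter group with standard generators $s_1,\dots,s_n$. Given a representation $\rho\colon W\to\mathrm{GL}_m(\mathbb Z)$, write $W(2^k)$ for the kernel of $\rho$ modulo $2^k$.

**Proposition 5.1.** *Suppose that $\rho(s_i)=1-2P_i$ for non-zero integer matrices $P_i$, and that $P_jP_i=0$ whenever $s_i$ and $s_j$ are distinct and commute. Then*
$$\operatorname{rad}W(2^k)\le W(2^{k+1})\qquad\text{for all }k\ge2.$$
*If $\rho$ is faithful, then $W(4)\ge W(8)\ge\cdots$ is a RFRS tower.*

*Proof.* Since $s_i^2=1$, we have $P_i^2=P_i$. A non-zero integer idempotent is non-zero modulo $2$.

In the Cayley graph of $W$, give the oriented edge from $w$ to $ws_i$ the value $c=\rho(w)P_i$. These values have four properties.

- The reverse edge has value $\rho(w)(1-2P_i)P_i=-c$.
- If $s_j\ne s_i$ commutes with $s_i$, the parallel edge from $ws_j$ to $ws_js_i$ has value $\rho(w)(1-2P_j)P_i=c$.
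- We have $\rho(ws_i)-\rho(w)=-2c$.
- We have $c\not\equiv-c\pmod4$.

Fix $k\ge2$. By the last property, the residue classes modulo $2^k$ of edge values fall into pairs of distinct, opposite classes. So we can choose integer matrices $f(c)$, depending only on $c\bmod 2^k$, such that
$$f(c)\equiv c\pmod{2^k},\qquad f(-c)=-f(c).$$

By the first two properties, $f(c)$ sums to zero around every defining relation of $W$. Hence its sum $\Phi(g)$ along a path from $1$ to $g$ is independent of the path.

Left translation by $W(2^k)$ preserves $c\bmod2^k$, and so preserves $f(c)$. Therefore $\Phi$ restricts to a homomorphism from $W(2^k)$ to the free abelian group $M_m(\mathbb Z)$. Summing the third property along a path gives
$$\rho(g)\equiv1-2\Phi(g)\pmod{2^{k+1}}.$$
If $g\in\operatorname{rad}W(2^k)$, then $\Phi(g)=0$, so $g\in W(2^{k+1})$. ∎

Everitt, Ratcliffe and Tschantz [ERT] show that for $2\le n\le7$, the level 2 congruence subgroup of $\mathrm O^+(n,1;\mathbb Z)$ is the reflection group of a finite-volume right-angled polytope in $\mathbb H^n$.

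Each generating reflection is $1-2P_i$, where $P_i$ is the orthogonal projection onto the normal line of a facet. This projection is integral because the reflection is congruent to $1$ modulo $2$. Perpendicular facets give $P_jP_i=0$. So Proposition 5.1 applies.

**Corollary 5.2.** *For $2\le n\le7$, the principal congruence subgroups of levels $4,8,16,\dots$ in $\mathrm O^+(n,1;\mathbb Z)$ form a RFRS tower.*

For $n=4$, a different congruence RFRS tower was found in [AS], with the help of a computer calculation.

## 6. Proof of Theorem B

Let $\rho$ be the faithful Tits representation of $W$ on $\mathbb Z^n$. Here $P_ix=\beta(x,e_i)e_i$. The symmetric form $\beta$ has $\beta(e_i,e_i)=1$, and for $i\ne j$ the value $\beta(e_i,e_j)$ is $0$ if $s_i,s_j$ commute and $-1$ otherwise. Proposition 5.1 applies to $\rho$.

Let $\epsilon_i(g)\in\mathbb Z/2$ be the parity of the number of letters $s_i$ in a word for $g$. Then
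$$\rho(g)\equiv1-2\sum_i\epsilon_i(g)P_i\pmod4.$$
The $P_i$ are linearly independent modulo $2$, so $W(4)=\bigcap_i\ker\epsilon_i=[W,W]$. This equality also appears in [KNS].

Colour the generators with $r$ colours so that distinct commuting generators have different colours. Let $W^\circ$ be the kernel of the resulting map $W\to(\mathbb Z/2)^r$. It contains $W(4)$.

**Lemma 6.1.** $\operatorname{rad}W^\circ\le W(4)$.

*Proof.* Fix $i$. Give the Cayley edge from $w$ to $ws_i$ the value $+1$ if $w$ has an even number of letters of the colour of $s_i$, and $-1$ otherwise. Give the edges of all other generators the value $0$.

These values change sign on reversing an edge, agree on parallel edges of commutation squares, and are $W^\circ$-invariant. As in §5, they define a homomorphism $W^\circ\to\mathbb Z$. It reduces to $\epsilon_i$ modulo $2$, so $\epsilon_i$ vanishes on $\operatorname{rad}W^\circ$. ∎

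**Lemma 6.2.** *Let $M$ be as in Theorem A. Let $\iota\colon\pi_1M\to W$ be injective, of length at most $\ell$, with image in $W^\circ$. Then for some $k\geq2$ with $[W:W(2^k)]\le3^{n^2\ell}$, the cover corresponding to $\iota^{-1}W(2^k)$ satisfies the conclusion of Theorem A.*

*Proof.* Note that $\ell\ge1$. Take the least $k\ge2$ with $2^{k+1}>3^\ell+1$. Then $2^{k-1}\le3^\ell$. Every matrix in $\rho(W)$ is congruent to $1$ modulo $2$, so $W/W(2^k)$ is a 2-group of order at most $2^{(k-1)n^2}\le3^{n^2\ell}$.

The preimage of $W^\circ\ge W(4)\ge\dots\ge W(2^k)$ is a partial RFRS tower. Suppose that $(*)$ fails for some closed trail. The product $g$ of the labels along this trail is non-trivial and has word length at most $\ell$. It is conjugate into $\operatorname{rad}W(2^k)$, so it lies in the normal subgroup $W(2^{k+1})$.

Each $\rho(s_i)$ has $\ell^1$ operator norm at most $3$. So the entries of the non-zero matrix $\rho(g)-1$ have absolute value at most $3^\ell+1<2^{k+1}$. They cannot all be divisible by $2^{k+1}$, a contradiction. Hence $(*)$ holds and Theorem A applies. ∎

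**Artin groups.** A right-angled Artin group on $a_1,\dots,a_n$ embeds by $a_i\mapsto s_is_i'$ in the corresponding graph product of infinite dihedral groups $\langle s_i,s_i'\rangle$ [HW]. This graph product is a right-angled Coxeter group on $2n$ generators. Give both $s_i$ and $s_i'$ the colour $i$. The image then lies in $W^\circ$, and lengths at most double. Lemma 6.2 gives the bound $3^{(2n)^2\cdot2\Lambda}=3^{8n^2\Lambda}$.

**Coxeter groups.** Apply Lemma 6.2 to the cover corresponding to $\iota^{-1}W^\circ$, with the lifted triangulation and labels. This cover has degree at most $2^r$, so we may take $\ell=2^r\Lambda$. The resulting subgroup $\iota^{-1}W(2^k)$ is normal in $\pi_1M$, and its index divides $[W:W(2^k)]\le3^{2^rn^2\Lambda}$.

**Polyhedra.** Let $P$ have $n$ faces, $a$ edges and $v$ ideal vertices, and let $W$ be its reflection group. Finite vertices have valence $3$ and ideal vertices have valence $4$. Euler's formula gives $a=3n-6-v$. Since $4v\le2a$, we get $v\le n-2$.

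Colour the faces with four colours, using the four colour theorem. Then $W^\circ$ is torsion-free and preserves orientation. The compact core $M$ of $\mathbb H^3/W^\circ$ is tiled by at most $16$ embedded copies of $P$ with its ideal vertices truncated. Triangulate $M$ by barycentric subdivision.

Each copy has $4a+8v\le16n$ triangles lying in the original faces of $P$. Each such triangle is shared by two copies, so $M$ has at most $128n$ of them. Label the dual edge through each one by the corresponding generator of $W$, and label all other dual edges by $1$.

This shows that the inclusion $\pi_1M\to W$ has length at most $128n$. Lemma 6.2 gives a fibered subgroup of index at most $3^{128n^3}$ in $W$. ∎

## 7. Volume bounds and the proof of Theorem C

### Triangulating the thick part

Let $\mu<1$ be a Margulis constant for both $\mathbb H^3$ and $\mathbb H^7$. For a hyperbolic manifold $M$, let $M_{\ge\varepsilon}$ be the set of points lying on no essential loop of length less than $\varepsilon$. The next lemma is a standard argument of Jørgensen and Thurston.

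**Lemma 7.1.** *For $0<\varepsilon\le\mu/2$ there is a constant $C_1=C_1(\varepsilon)$ with the following property. Let $M$ be an orientable finite-volume hyperbolic 3-manifold with no closed geodesic of length at most $\varepsilon$. Then some compact core containing $M_{\ge\varepsilon}$ has a triangulation with at most $C_1\operatorname{vol}(M)$ tetrahedra, whose lifts to $\mathbb H^3$ have diameter at most $C_1$.*

*Proof.* The complement of $M_{\ge\varepsilon}$ consists of cusps. Their lifts are horoballs at mutual distance at least $\log2$.

Put $\delta=\varepsilon/100$. Choose a maximal $\delta$-separated subset of $\partial M_{\ge\varepsilon}$. Add a maximal $\delta$-separated set of points of $M_{\ge\varepsilon}$ at distance at least $\delta$ from that boundary. The resulting set of *sites* is $\delta$-separated and is $2\delta$-dense in $M_{\ge\varepsilon}$. By packing, it has $O_\varepsilon(\operatorname{vol}M)$ points. Consider the Voronoi tessellation of $\mathbb H^3$ for the lifted sites.

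Place a lifted cusp at $\{z>1\}$ in the upper half-space. Every site has height $1$ or height at most $e^{-\delta}$. Those of height $1$ are $1$-dense in the Euclidean plane $z=1$. The distance $d$ from a point $(y,z)$ to a site $(x,h)$ satisfies
$$\cosh d=\frac{|x-y|^2+z^2+h^2}{2zh}.$$
This is at most $(z^2+2)/(2z)$ for some site of height $1$, and at least $ze^\delta/2$ for every lower site. So above a height $z_0>1$ depending only on $\delta$, the nearest sites have height $1$, and the tessellation consists of vertical prisms.

Delete $\{z>2z_0\}$ in every lifted cusp. The remaining cells are convex polyhedra with their ideal vertices truncated. Each lies within distance $2\delta+\log(2z_0)$ of its site. By packing again, each has a bounded number of faces. The second barycentric subdivision of the quotient is the required triangulation. ∎

**Corollary 7.2.** *For each $\varepsilon>0$ there is $C(\varepsilon)$ with the following property. Let $M$ be a closed orientable hyperbolic 3-manifold of systole greater than $\varepsilon$. In any partial RFRS tower over $M$, every cover of systole greater than $C(\varepsilon)\operatorname{vol}(M)$ satisfies the conclusion of Theorem A.*

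*Proof.* We may assume $\varepsilon\le\mu/2$. In the triangulation of Lemma 7.1, every closed trail is homotopic to a loop of length at most $2C_1^2\operatorname{vol}(M)$. So if the systole of the cover is larger than this, no essential closed trail has a closed lift. ∎

### Totally geodesic submanifolds

From now on, $W(m)$ is the principal congruence subgroup of level $m$ in $\mathrm O^+(7,1;\mathbb Z)$. The group $W(4)$ is torsion-free by Minkowski's lemma.

**Proposition 7.3.** *There is an absolute constant $C_0$ with the following property. Suppose that $\Delta\le W(4)$ preserves a totally geodesic $\mathbb H^3\subset\mathbb H^7$, and that $M=\mathbb H^3/\Delta$ is orientable and has finite volume. Then $\mathbb H^3/(\Delta\cap W(2^k))$ fibers for all $k\ge C_0\operatorname{vol}(M)$.*

*Proof.* Let $Y=\mathbb H^7/W(4)$, which has finite volume. Fix $\varepsilon\le\mu/2$ smaller than the length of its shortest closed geodesic. Let $o=(0,\dots,0,1)$ in the hyperboloid model. Choose $C_2$ such that the compact set $Y_{\ge\varepsilon}$ lies within distance $C_2$ of the image of $o$. These choices do not depend on $\Delta$.

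The map $M\to Y$ is totally geodesic and $\pi_1$-injective. So Lemma 7.1 applies to $M$, and gives a triangulated core with $t\le C_1\operatorname{vol}(M)$ tetrahedra.

Since $\Delta$ is not virtually abelian, the image of $M$ is not contained in a cusp of $Y$. Hence some $x\in\mathbb H^3$ projects into $Y_{\ge\varepsilon}$. This point also projects into $M_{\ge\varepsilon}$. Choose $w\in W(4)$ with $d(wx,o)\le C_2$.

By Corollary 5.2, the groups $\Delta\cap W(2^j)$ for $2\le j\le k$ form a partial RFRS tower. Suppose that $(*)$ fails for some closed trail. Join this trail to a tetrahedron containing the image of $x$, by a dual path with fewer than $t$ edges. We obtain an element
$$1\ne g\in\operatorname{rad}(\Delta\cap W(2^k))\le W(2^{k+1}),\qquad d(x,gx)\le4tC_1.$$

Then $g'=wgw^{-1}$ lies in $W(2^{k+1})$, and $d(o,g'o)\le4tC_1+2C_2$. The number $\cosh d(o,g'o)$ is the last diagonal entry of $g'$, so it is an integer congruent to $1$ modulo $2^{k+1}$. It is greater than $1$ because $W(4)$ acts freely. Therefore
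$$2^{k+1}<\exp\bigl(4C_1^2\operatorname{vol}(M)+2C_2\bigr).$$

Since $\operatorname{vol}(M)\ge1/C_1$, we can choose $C_0$ so that $k\ge C_0\operatorname{vol}(M)$ forces $k\ge2$ and contradicts this inequality. For such $k$, condition $(*)$ holds and Theorem A applies. ∎

### Bianchi groups

**Lemma 7.4.** *For every imaginary quadratic field $K$ there is a homomorphism $\rho\colon\mathrm{SL}_2(\mathcal O)\to\mathrm O^+(7,1;\mathbb Z)$ with kernel $\{\pm1\}$. It induces the standard action on a totally geodesic $\mathbb H^3$, and $\rho(\Gamma_K(m))\le W(m)$ for every $m\ge1$.*

*Proof.* Let $L_0$ be the lattice of Hermitian matrices
$$X=\begin{pmatrix}a&z\\ \bar z&b\end{pmatrix},\qquad a,b\in\mathbb Z,\quad z\in\mathcal O,$$
with the bilinear form determined by $\langle X,X\rangle=-2\det X$. It has signature $(3,1)$. The group $\mathrm{SL}_2(\mathbb C)$ acts on $L_0\otimes\mathbb R$ by $X\mapsto gXg^*$, and this gives its standard action on $\mathbb H^3$.

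The lattice $L_0$ is the orthogonal sum of a unimodular hyperbolic plane $\Pi$ and of $\mathcal O$ with the form $\operatorname{Tr}(z\bar z')$. Write $\mathcal O=\mathbb Z+\mathbb Z\omega$ with $\tau=\operatorname{Tr}\omega\in\{0,1\}$. By Lagrange's theorem, $2|\omega|^2-\tau=x_1^2+\dots+x_4^2$ for some integers $x_i$. Then
$$1\mapsto(1,1,0,0,0,0),\qquad\omega\mapsto(\tau,0,x_1,x_2,x_3,x_4)$$
embeds $\mathcal O$ isometrically in $\mathbb Z^6$.

So $L_0$ embeds in $L=\Pi\oplus\mathbb Z^6$. This lattice is odd, unimodular and of signature $(7,1)$, hence isomorphic to $\mathbb Z^{7,1}$. Define $\rho$ by extending the action of $\mathrm{SL}_2(\mathbb C)$ by the identity on $L_0^\perp$. Since $\mathrm{SL}_2(\mathbb C)$ is connected, $\rho$ preserves each sheet of the hyperboloid.

It remains to show that $(\rho(g)-1)L\subset mL$ for $g\in\Gamma_K(m)$. The case $m=1$ gives integrality.

The orthogonal projection of $L$ to $L_0\otimes\mathbb Q$ lies in the dual lattice $L_0^\vee$. So it suffices to prove that $gXg^*-X\in mL_0$ for all $X\in L_0^\vee$.

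Such an $X$ has $a,b\in\mathbb Z$, and its entry $z$ lies in the inverse different $\mathcal O/\sqrt{d_K}$. In particular $z+\bar z\in\mathbb Z$. Hence
$$X=A+zJ,\qquad A=\begin{pmatrix}a&0\\ z+\bar z&b\end{pmatrix}\in M_2(\mathbb Z),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Since $gJg^{T}=J$, we have
$$gXg^*-X=(gAg^*-A)+z\,gJ(g^*-g^{T}).$$

The first term lies in $mM_2(\mathcal O)$. The entries of $g^*-g^T$ lie in $m\sqrt{d_K}\,\mathbb Z$, so the second term also lies in $mM_2(\mathcal O)$. The sum is Hermitian, and therefore lies in $mL_0$. ∎

*Proof of Theorem C.* The map $\rho$ embeds $\Gamma_K(4)$ in $W(4)$. By Corollary 5.2, the groups
$$\Delta_k=\Gamma_K(4)\cap\rho^{-1}W(2^k),\qquad k\ge2,$$
form a RFRS tower. By Lemma 7.4 we have $\Delta_k\ge\Gamma_K(2^k)$, so they are congruence subgroups.

Humbert's formula gives the covolume of $\mathrm{PSL}_2(\mathcal O)$ as $|d_K|^{3/2}\zeta_K(2)/(4\pi^2)$. We have $\zeta_K(2)\le\zeta(2)^2$ and $[\mathrm{SL}_2(\mathcal O):\Gamma_K(2^k)]\le2^{8k}$. So the volume of $\mathbb H^3/\Gamma_K(4)$ is at most an absolute constant times $|d_K|^{3/2}$.

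By Proposition 7.3, $\mathbb H^3/\Delta_k$ fibers for all $k\ge C|d_K|^{3/2}$, with $C$ absolute. So does its finite cover $\mathbb H^3/\Gamma_K(2^k)$. The index estimate $2^{8k}$ gives the degree bound.

Finally, let $q$ be a rational form of signature $(3,1)$. By the Hasse–Minkowski theory it embeds in $\mathbb Q^{7,1}$, since it does so over $\mathbb R$ and the codimension is at least three.

Extend isometries by the identity on the orthogonal complement, and call the extension $\rho$. Then $\rho(g)-1$ is a fixed rational linear function of $g-1$. So the preimage of each $W(2^k)$ in $\mathrm{SO}^+(q;\mathbb Z)$ is a congruence subgroup. Apply Proposition 7.3 to $\Delta=\rho(\mathrm{SO}^+(q;\mathbb Z))\cap W(4)$. ∎
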